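# Positivity of the critical GJMS operator on manifolds of arbitrary topology

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A basic aim of conformal geometry is to extend the uniformization theorem to higher dimensions. Let $M$ be a closed connected manifold of even dimension $n=2m\ge 4$. The role of the Laplacian is played by the operator $P_g=(-\Delta_g)^m+\cdots$ of Graham, Jenne, Mason and Sparling [10], which is the Paneitz operator when $n=4$. The role of the Gauss curvature is played by Branson's $Q$-curvature [1]. They satisfy
$$P_{e^{2w}g}=e^{-nw}P_g,\qquad Q_{e^{2w}g}=e^{-nw}(Q_g+P_gw).$$
Hence
$$E_g(u)=\int_M u\,P_gu\,dV_g\qquad\text{and}\qquad \kappa(g)=\int_M Q_g\,dV_g$$
depend only on the conformal class. On the round sphere, $\kappa$ equals $\Lambda=(n-1)!\,\omega_n$, where $\omega_n$ is the volume of $S^n$.

Unlike the Dirichlet integral, $E_g$ need not be positive. Following [6], we call $g$ *admissible* if $P_g\ge0$ and the kernel of $P_g$ consists of the constants. The variational theory of T. Branson, S.-Y. A. Chang and P. Yang [2], [4] rests on this hypothesis. So does the theorem of S. Brendle [3, Theorem 1.1]: if the initial metric is admissible with $\kappa<\Lambda$, and $f$ is a positive smooth function, then the flow
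$$\frac{\partial}{\partial t}g=-\Big(Q-\frac{\overline Q\,f}{\overline f}\Big)g \tag{1.1}$$
exists for all time and converges to a metric for which $Q/f$ is constant. Here a bar denotes the mean value.

It is natural to ask which manifolds can be uniformized in this way. In dimension four, sufficient conditions for admissibility were found by M. Eastwood and M. Singer [8], M. Gursky [12], and M. Gursky and J. Viaclovsky [13]. They all require a nonnegative Yamabe constant, which restricts the topology. In higher dimensions, Einstein metrics are admissible if the scalar curvature is nonnegative or the first Laplace eigenvalue is large enough (see [6]). Z. Djadli and A. Malchiodi [7] and C. B. Ndiaye [19] obtained metrics of constant $Q$-curvature without positivity, but their min-max method gives neither uniqueness nor convergence of the flow.

We show that there is no topological obstruction in any dimension.

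**Theorem 1.1.** *Every closed connected manifold of even dimension $n\ge4$ carries an admissible metric with $\kappa<0$. More precisely, for every metric $g$ and every $\varepsilon>0$ there is an admissible metric $\tilde g$ with the following properties:*

1. *$\tilde g=g$ outside a set of volume less than $\varepsilon$, and $C(n)^{-1}g\le\tilde g\le C(n)g$ everywhere;*
2. *$\kappa(\tilde g)<-1/\varepsilon$, and the first nonzero eigenvalue of $P_{\tilde g}$ exceeds $1/\varepsilon$.*

Thus every such manifold has conformal classes that behave like a surface of higher genus.

**Corollary 1.2.** *Every closed connected manifold of even dimension $n\ge4$ has a conformal class with the following property. For each positive smooth function $f$, the class contains exactly one metric with $Q=-f$, and the flow (1.1) converges to a constant multiple of it from every initial metric in the class.*

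Admissibility and $\kappa<0$ are also the geometric hypotheses under which a finite Polyakov–Liouville measure is constructed in [6]. That construction is therefore available on all these manifolds.

We next ask whether admissible metrics satisfy an $h$-principle. Let $\mathcal A$ be the space of admissible metrics on $M$ with the $C^\infty$ topology. Let $\mathcal A^-$ be the subset where $\kappa<0$, and let $\mathcal T$ be the subset where $Q=-1$. The space $\mathcal T$ is the analogue of the space of hyperbolic metrics on a surface. The answer depends on the dimension.

**Theorem 1.3.** *Suppose that $4\le n\le14$. Then $\mathcal A^-$ is dense in the space of all metrics in the $C^{0,\alpha}$ topology, for every $0<\alpha<1$. Moreover, $\mathcal A$, $\mathcal A^-$ and $\mathcal T$ are contractible.*

**Theorem 1.4.** *Suppose that $n\ge16$. Then, for every $M$ and every $0<\alpha<1$, the set $\mathcal A$ is not dense in the $C^{0,\alpha}$ topology.*

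We do not decide whether $\mathcal A$ is contractible, or $C^0$-dense, for $n\ge16$.

The existence proofs insert many small copies of a local model into a given metric. This scheme goes back to J. Lohkamp's work on negative Ricci curvature [15], [16]. Here its effect is to add a large multiple of $\int|\nabla u|^2$ to $E_g(u)$. For a small perturbation of the Euclidean metric, the average gain has the sign of $14-n$ to second order, which explains the threshold. To cover all dimensions we build a model that is far from Euclidean, out of a perforated hyperbolic surface and Riemannian Schwarzschild metrics. It uses the zero modes on products of a hyperbolic surface with a sphere, observed for $n=4$ in [8]. It also uses the principle, familiar from homogenization [5], that many small holes impose a Dirichlet condition.

In Section 2 we describe the insertion. In Sections 3 and 4 we construct the model, and in Section 5 we prove Theorem 1.1 and Corollary 1.2. Section 6 treats perturbations of the Euclidean metric. Theorems 1.3 and 1.4 are proved in Sections 7 and 8.

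## 2. Insertion of a local model

We use the following standard facts [1], [9], [10], [11]. The operator $P_g$ and the function $Q_g$ are universal polynomial expressions of weight $n$ in the curvature and covariant derivatives. The operator $P_g$ is formally self-adjoint, and $P_g1=0$. If $g$ is Ricci-flat, then $P_g=(-\Delta_g)^m$ and $Q_g=0$.

A quadratic form and its polarization are denoted by the same letter. We put
$$\|u\|_{*,U}^2=\sum_{j=1}^m\int_U|\nabla^ju|^2,$$
and omit $U$ when it is the whole manifold.

For $u$ supported in a chart, $E_g(u)$ is a sum of terms
$$\int F(g)*\partial^{j_1}g*\cdots*\partial^{j_p}g*\partial^ku*\partial^lu\,dx,\qquad 1\le k,l\le m,\quad \sum j_i+k+l=n, \tag{2.1}$$
with $F$ smooth and $j_i\ge1$. Indeed, integration by parts leaves only such terms and one term $\int Vu^2$, and $V=0$ because $P_g1=0$.

The same argument works with covariant derivatives. Hence, if the curvature of $g$ and its derivatives are bounded and $g'$ is close to $g$, then
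$$|E_{g'}(u)-E_g(u)|\le C\|g'-g\|_{C^n}\|u\|_*^2 \tag{2.2}$$
for compactly supported $u$. The constant does not depend on the injectivity radius.

On a closed manifold, Gårding's inequality gives, for each $\eta>0$,
$$E_g(u)\ge(1-\eta)\|\nabla^mu\|_{L^2}^2-C_\eta\|\nabla u\|_{L^2}^2. \tag{2.3}$$
Thus $g$ is admissible if and only if $E_g(u)\ge c\|u\|_*^2$ for some $c>0$. This is an open condition.

Let $\delta$ be the Euclidean metric. A *model* is a metric $b$ on $\mathbb R^n$ that equals $\delta$ outside a compact set. We put $\kappa(b)=\int Q_b\,dV_b$ and, for any smooth $u$,
$$q_b(u)=\int_{\mathbb R^n}u\,\big(P_bu\,dV_b-(-\Delta)^mu\,dx\big).$$
By (2.1), this quadratic form depends only on $du$ near the support of $b-\delta$.

Suppose that this support lies in $B_1$, and let $g$ be a metric on $M$. For small $r$, choose points $x_a$ such that the balls $B_r(x_a)$ are disjoint and the balls $B_{Cr}(x_a)$ cover $M$. Their number is comparable to $r^{-n}$. Choose an orthonormal frame at each $x_a$. For $\rho\le r/2$ put
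$$R=r/\rho,\qquad \mu=\rho^2r^{-n},\qquad \iota_a(x)=\exp_{x_a}(\rho x).$$
The metrics $g_a=\rho^{-2}\iota_a^*g$ equal $\delta+O(\rho^2)$ in every $C^k(B_1)$. Define $\tilde g$ by
$$\rho^{-2}\iota_a^*\tilde g=g_a+b-\delta\quad\text{on }B_1,$$
and by $\tilde g=g$ elsewhere. Let $u_a=\rho^{-1}u\circ\iota_a$. Scale invariance and (2.1) give
$$E_{\tilde g}(u)=E_g(u)+\rho^2\sum_a\Big(q_b(u_a)+O\big(\rho^2\|b-\delta\|_{C^n}\big)\|u_a\|_{*,B_1}^2\Big). \tag{2.4}$$

On $B_R$, write $u_a$ as a polynomial of degree at most $m-1$ plus a function $\phi_a$ whose derivatives of order at most $m-1$ have mean zero. Splitting off the affine part of the polynomial at the origin, we have
$$u_a=\text{const}+v_a\cdot x+p_a+\phi_a .$$
The following estimates hold, the second one for $r\le r(\eta)$:
$$\sum_{j=1}^m\|\nabla^j\phi_a\|_{L^{n/j}(B_R)}\le C\|\nabla^m\phi_a\|_{L^2(B_R)}, \tag{2.5}$$
$$\rho^2\sum_a\|\nabla^m\phi_a\|^2_{L^2(B_R)}\le(1+\eta)\|\nabla^mu\|_{L^2}^2+C_\eta\|\nabla u\|_{L^2}^2, \tag{2.6}$$
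$$\rho^2\sum_a|v_a|^2+\sum_a\|p_a\|_{*,B_1}^2\le C\mu\|u\|_*^2, \tag{2.7}$$
$$\rho^2\sum_a|v_a|^2\ge c\mu\|\nabla u\|_{L^2}^2-C\mu r^2\|u\|_*^2. \tag{2.8}$$

The first is the scale-invariant Sobolev–Poincaré inequality. The left side of (2.6) equals $\sum_a\int_{B_r(x_a)}|\partial^mu|^2dx$ in normal coordinates, so (2.6) follows by interpolation. Before rescaling, all derivatives of positive order of the polynomial are bounded on $B_r(x_a)$ by $Cr^{-n/2}\|u\|_{*,B_r(x_a)}$. This gives (2.7). It also shows that $v_a$ differs from the mean of $\partial u$ on $B_r(x_a)$ by at most $Cr^{1-n/2}\|u\|_{*,B_r(x_a)}$. Poincaré's inequality for $\partial u$ on the balls $B_{Cr}(x_a)$ now gives (2.8).

Our main task is to prove the following statement.

**Proposition 2.1.** *For every even $n\ge4$ there are a model $b$ with $\kappa(b)<0$, a number $c_0\in(0,1)$, and a quadratic form $\tau$ on $\mathbb R^n$ with $\operatorname{tr}\tau>0$, such that*
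$$(1-c_0)\int_{\mathbb R^n}|\nabla^m\phi|^2+q_b(\phi+v\cdot x)\ge\tau(v) \tag{2.9}$$
*for all $\phi\in C_c^\infty(\mathbb R^n)$ and $v\in\mathbb R^n$.*

## 3. Hyperbolic surfaces and Schwarzschild caps

Let $(S,g_S)$ be the unit sphere of dimension $n-2$. In this section and the next, we consider products $(\Sigma\times S,\sigma+g_S)$, where $(\Sigma,\sigma)$ is a surface. A norm over $U\subset\Sigma$ means the norm over $U\times S$. We decompose $u=\sum_{\ell\ge0}u_\ell$ into spherical harmonics on $S$, and regard $u_\ell$ as a function on $\Sigma$ with values in $L^2(S)$.

If $\sigma$ has curvature $-1$, then
$$Pu_\ell=\prod_{j=0}^{m-1}\big(-\Delta_\sigma+(\ell+2j)(\ell+2j-1)\big)u_\ell,\qquad Q=-(n-2)!. \tag{3.1}$$
To see this, take $\sigma=y^{-2}(dt^2+dy^2)$. Then $y^2(\sigma+g_S)$ is the Euclidean metric on the complement of a line, so $P=y^n(-\Delta_{\mathbb R^n})^m$. On the $\ell$-th component, $P$ is an invariant differential operator on the hyperbolic plane, hence a polynomial in $\Delta_\sigma$. The polynomial is determined by
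$$\Delta_{\mathbb R^n}(y^sY_\ell)=(s-\ell)(s+\ell+n-3)\,y^{s-2}Y_\ell,\qquad \Delta_\sigma y^s=s(s-1)y^s,$$
where $Y_\ell$ is a spherical harmonic of degree $\ell$. Finally, $Q=-P\log y$ and $-\Delta_\sigma\log y=1$.

Write the product in (3.1) as $\sum_{k=0}^mc_{k\ell}(-\Delta_\sigma)^k$. Then $c_{00}=c_{01}=0$, and every other $c_{k\ell}$ is positive and comparable to $(1+\ell)^{n-2k}$. Put $D^{2i}=\Delta_\sigma^i$ and $D^{2i+1}=\nabla_\sigma\Delta_\sigma^i$, and define a nonnegative function on $\Sigma$ by
$$e(u)=\sum_{k,\ell}c_{k\ell}|D^ku_\ell|^2 .$$
Then $E(u,u')=\int e(u,u')$ whenever one of $u,u'$ has compact support in the hyperbolic region.

If the closed $1$-neighbourhood $U^+$ of $U$ in a complete surface is hyperbolic, then
$$C^{-1}\int_Ue(u)\le\|u\|_{*,U}^2\le C\int_{U^+}\big(e(u)+|u_1|^2\big),\qquad C=C(n). \tag{3.2}$$
The first inequality is clear. For the second, we use the interior estimate
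$$\sum_{i=1}^k\|\nabla^if\|^2_{L^2(B_{1/4})}\le C\sum_{i=1}^k\|D^if\|^2_{L^2(B_{1/2})}$$
in the hyperbolic plane. Apply it to the lifts of $u_\ell$ by the exponential map, and integrate over the centres. Then multiply by $(1+\ell)^{n-2k}$ and sum. No bound on the injectivity radius is needed.

The density $e(u)$ does not control $u_1$ itself. We now construct a cap that does. The Riemannian Schwarzschild metric
$$g_{\rm Sch}=V\,dt^2+V^{-1}dr^2+r^2g_S,\qquad V=1-r^{3-n},\quad r\ge1,\quad t\in\mathbb R/\tfrac{4\pi}{n-3}\mathbb Z,$$
is a complete Ricci-flat metric on $\mathbb R^2\times S$. We have $r^{-2}g_{\rm Sch}=\sigma_*+g_S$. The metric $\sigma_*$ is complete, has finite area, and is asymptotic in every $C^k$ to the hyperbolic cusp $r^{-2}(dt^2+dr^2)$.

**Lemma 3.1.** *The metric $\sigma_*+g_S$ satisfies $\int Q\,dV=0$, and $E(u)\ge c\|u\|_*^2$ for all $u\in C_c^\infty(\mathbb R^2\times S)$.*

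*Proof.* We have $Q\,dV=-(-\Delta_{\rm Sch})^m\log r\;dV_{\rm Sch}$. Its integral over $\{r\le T\}$ is a boundary term of size $O(T^{1-n}T^{n-2})$. This proves the first claim.

Let $H^m$ be the completion of $C_c^\infty$ in the Sobolev norm of the product metric. It contains the constants. The form $E$ is continuous on $H^m$, and it is nonnegative because $P_{\rm Sch}=(-\Delta_{\rm Sch})^m$.

For functions compactly supported in a hyperbolic cusp we have $\int|u_\ell|^2\le4\int|\nabla_\sigma u_\ell|^2$. By (3.2) and (2.2), it follows that $E(u)\ge c\|u\|_{H^m}^2$ if $u$ is supported far out in the end. A partition of unity and Gårding's inequality give
$$\|u\|_{H^m}^2\le C\,E(u)+C\|u\|_{L^2(U)}^2\qquad(u\in H^m)$$
for a compact set $U$. By Rellich's theorem, $E$ is coercive modulo its null space. It remains to show that a solution $u\in H^m$ of $Pu=0$ is constant.

The exponential map of $\sigma_*$ has multiplicity $O(r)$ on a unit ball. Interior estimates for the lift of $u$ therefore give $|\nabla^ju|=O(r^{1/2})$ in the product metric, for every $j$. In the Schwarzschild metric this reads $|\nabla^ju|=O(r^{1/2-j})$. In particular, $\Delta_{\rm Sch}^ku\to0$ at infinity for $k\ge1$. Since $\Delta_{\rm Sch}^mu=0$, repeated use of the maximum principle gives $\Delta_{\rm Sch}u=0$. By Bochner's formula, $|\nabla u|_{\rm Sch}^2$ is subharmonic. It tends to zero at infinity, so it vanishes. ∎

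Replace $V$ by $1-\chi(r/r_0)r^{3-n}$, where $\chi$ is a cutoff function equal to $1$ on $[0,1]$. We fix $r_0$ so large that, by (2.2), the resulting metric $\sigma_0$ still satisfies $E(u)\ge c\|u\|_*^2$, and $|\int Q\,dV|<\Lambda/4$. The end of $\sigma_0$ is an exact cusp
$$ds^2+l_0^2e^{-2s}d\theta^2,\qquad s\ge0,\quad\theta\in\mathbb R/\mathbb Z .$$
Sets of the form $\{s\le T\}$ are understood to include the compact part of the surface.

For small $\lambda>0$, define $\sigma_\lambda$ by replacing $l_0e^{-s}$ with
$$l_0e^{-s}+\zeta(s)\frac{\lambda^2}{4l_0}e^s,$$
where $0\le\zeta\le1$, $\zeta=0$ near $s=0$, and $\zeta=1$ for $s\ge\frac12$. For $s\ge\frac12$ this function equals $\lambda\cosh(s-s_\lambda)$, with $s_\lambda=\log(2l_0/\lambda)$. Thus the *cap*
$$Z_\lambda=\{s\le s_\lambda\}$$
is a disc, hyperbolic for $s\ge\frac12$, whose boundary is a geodesic of length $\lambda$. As $\lambda\to0$, the metrics $\sigma_\lambda$ converge smoothly on compact sets to $\sigma_0$, and the area of $\{1\le s\le s_\lambda\}$ converges to that of the cusp $\{s\ge1\}$. Hence, for small $\lambda$,
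$$\int_{Z_\lambda\times S}Q\,dV<\Lambda/2. \tag{3.3}$$

Let $K=\{s\le2\}$. For a smooth function $u$, put
$$E_K(u)=E(\tilde u)-\int_{\{s\ge1\}}e(\tilde u),$$
where $\tilde u$ has compact support and equals $u$ on $K\times S$. Integration by parts in the hyperbolic region shows that $E_K(u)$ does not depend on the choice of $\tilde u$, and does not change when a constant is added to $u$.

**Lemma 3.2.** *There are $c,\lambda_0>0$ such that, for $\lambda\le\lambda_0$ and every smooth $u$ on $Z_\lambda\times S$,*
$$E_K(u)+\int_{\{1\le s\le s_\lambda\}}e(u)\ \ge\ c\,\mathcal N,\qquad\text{where}\quad \mathcal N=\|u\|_{*,K}^2+\int_{\{1\le s\le s_\lambda\}}e(u).$$

*Proof.* We may assume that $u$ has mean zero on $K\times S$. Then $\|u\|^2_{H^m(K)}\le C\mathcal N$. On $0\le s\le s_\lambda$, the area element lies between $l_0e^{-s}ds\,d\theta$ and twice this. We apply Hardy's inequality
$$\int_1^Tf^2e^{-s}ds\le C\int_1^2f^2ds+C\int_1^T(f')^2e^{-s}ds$$
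to $u_0$ and $u_1$, and then use (3.2). This gives $\|u\|^2_{H^m(\{s\le s_\lambda-1\})}\le C\mathcal N$, with $C$ independent of $\lambda$.

Let $J$ be a large integer. If $\lambda$ is small in terms of $J$, then $s_\lambda>J+3$. By (2.2), we then also have $E\ge c\|\cdot\|_*^2$ on functions supported in $\{s\le J+2\}$, with $c$ independent of $J$. Choose $j\in\{2,\dots,J+1\}$ such that
$$\|u\|^2_{H^m(\{j\le s\le j+1\})}\le C\mathcal N/J,$$
and cut off $u$ across this annulus to obtain $\tilde u$. For some $c'\in(0,1)$ independent of $J$, we get
$$c'\Big(\|u\|_{*,K}^2+\int_{\{1\le s\le j\}}e(u)\Big)\le E(\tilde u)\le E_K(u)+\int_{\{1\le s\le j\}}e(u)+\frac{C\mathcal N}{J}.$$
Now add the integral of $e(u)$ over $\{j\le s\le s_\lambda\}$, and fix $J$ with $C/J<c'/2$. ∎

We decrease $\lambda_0$ so that (3.3) also holds for $\lambda\le\lambda_0$.

## 4. Construction of the model

Consider a hyperbolic end $dr^2+f(r)^2d\theta^2$, where $f$ is a multiple of $\cosh r$ or $\sinh r$. After division by $\cosh^2r$, the product metric extends smoothly across a circle at $r=\infty$. Smooth coordinates near this circle are $(\theta,e^{-r}\xi)$, where $\xi\in S\subset\mathbb R^{n-1}$. We call this *closing up* the end.

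**Lemma 4.1.** *Let $w'$ be smooth on the closed-up end, and let $w\in H^m_{\rm loc}$ satisfy $\int(e(w)+|w_1|^2)<\infty$. Then no term at infinity arises when $\int w\,Pw'$ is integrated by parts into $\int e(w,w')$.*

*Proof.* In the product metric, $w'-w_0'$ and all derivatives of $w'$ of positive order are $O(e^{-r})$, hence square integrable. The average $w_0'$ is a smooth function of $(\theta,e^{-2r})$. Thus $\partial_rw_0'$ and $D^kw_0'$, $k\ge2$, are $O(e^{-2r})$.

By (3.2), $\|w\|_*$ is finite near infinity, and so is $\|w-w_0\|_{L^2}$. Since $w_0$ has finite Dirichlet integral and $1/f$ is integrable at infinity, $\int w_0(r,\theta)^2d\theta$ is bounded.

Let $\chi(r)$ cut off on $[T,T+1]$. In $\int e(\chi w,w')$, consider the terms in which $\chi$ is differentiated. Those containing the undifferentiated $w_0$ have the form $\int w_0\langle D^k\chi,D^kw_0'\rangle$ and are $O(e^{-T})$. The others are bounded by products of tails of $L^2$ norms. All of them tend to zero as $T\to\infty$. ∎

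In particular, the lemma applies with $w=w'$.

**The surface.** Let $D$ and $D_2$ be the discs of radius $1$ and $2$ in $\mathbb C$. For large $N$, put
$$\Omega_N=D_2\setminus\bigcup_{a=1}^N\overline B(z_a,\epsilon/N),\qquad z_a=e^{2\pi ia/N}.$$
With its complete hyperbolic metric, $\Omega_N$ consists of a compact core of area $2\pi(N-1)$, one outer funnel, and $N$ inner funnels. The inner funnels are bounded by geodesics of a common length $\lambda$. The Schwarz lemma, applied to the annulus $\epsilon/N<|z-z_a|<1/N$, gives $\lambda\le2\pi^2/\log(1/\epsilon)$. We fix $\epsilon$, independently of $N$, so that $\lambda\le\lambda_0$.

Replace each inner funnel by a copy $Z_a$ of $Z_\lambda$, and let $K_a\subset Z_a$ be the copy of $K$. The part $\{s\ge1\}$ of each cap is identified with a part of the funnel that it replaces. We obtain a smooth surface $\Sigma_N$ diffeomorphic to $\mathbb R^2$. Closing up the outer end of $\Sigma_N\times S$ gives a closed conformal manifold $X_N$. It is diffeomorphic to $\partial(B^2\times B^{n-1})=S^n$. We write $E_N$ for its quadratic form.

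To compute $\kappa(X_N)$, use a conformal factor on $\Sigma_N$ that equals $\cosh^{-2}r$ near the closed outer funnel and equals $1$ outside a small neighbourhood of it. The funnel part becomes the product of a circle and a hemisphere, where $Q=0$. On the rest, the conformal change contributes no boundary term, since $\log\cosh r$ is even in $r$. As $2\pi(n-2)!\,\omega_{n-2}=\Lambda$, we find from (3.1) and (3.3) that
$$\kappa(X_N)\le-(N-1)\Lambda+N\Lambda/2<0. \tag{4.1}$$

By Lemma 4.1, $E_N(w)$ is the sum of the terms $E_{K_a}(w)$ and the integral of $e(w)$ over the complement of the sets $\{s<1\}$. Lemma 3.2 then gives
$$E_N(w)\ge\int_{\Sigma_N\setminus\bigcup Z_a}e(w)+c\sum_a\Big(\|w\|_{*,K_a}^2+\int_{Z_a\cap\{s\ge1\}}e(w)\Big) \tag{4.2}$$
for all $w\in C^\infty(X_N)$, with $c$ independent of $N$. In particular, $X_N$ is admissible.

**The limit $N\to\infty$.** Let $\pi_N:D\to\Omega_N$ be the universal covering with $\pi_N(0)=0$ and $\pi_N'(0)>0$. The Schwarz lemma gives $\pi_N'(0)\ge1-\epsilon/N$. Any subsequential limit of $\pi_N$ is therefore nonconstant. It omits the unit circle by Hurwitz's theorem, because the points $z_a$ become dense there. So it maps $D$ to $D$, and by the Schwarz lemma it is the identity. Thus $\pi_N\to{\rm id}$ locally smoothly.

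Give $D$ the Poincaré metric, and let $D'\subset D$ be a compact disc centred at $0$. For large $N$, the map $\pi_N$ is injective on the $\lambda_0$-neighbourhood of $D'$, so $\pi_N(D')$ misses the boundaries of the inner funnels. The point $0$ lies in none of these funnels, since rotation permutes them and fixes $0$. Hence $\pi_N$ embeds $D'$ isometrically in $\Sigma_N\setminus\bigcup Z_a$.

For $w\in C^\infty(X_N)$, we define functions $\tilde w_0,\tilde w_1$ on the whole disc $D_2$. They agree with $w_0,w_1$ outside the sets $K_a$. On $\{1\le s\le2\}$, we use a cutoff function to pass from $w_0$ to its mean over $K_a$, and from $w_1$ to zero. We extend by these constants over the rest of the funnel and over the hole.

The norm $\|w\|_{*,K_a}$ includes derivatives along $S$, so it controls $\|w_1\|_{L^2(K_a)}$. By (4.2) and the conformal invariance of the Dirichlet integral,
$$\int_{D_2}\big(|\nabla\tilde w_0|^2+|\nabla\tilde w_1|^2\big)\le CE_N(w). \tag{4.3}$$
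For $N\ge N(D')$ we have $\pi_N(D')\subset D$, so that also
$$E_N(w)\ge\int_{D'}e(w\circ\pi_N)+c\int_{D_2\setminus D}|\nabla\tilde w_0|^2 . \tag{4.4}$$

The function $\tilde w_1$ vanishes on the holes. Poincaré's inequality on the discs $B(z_a,10/N)$ gives, in the Euclidean metric,
$$\int_{\{1-1/N<|z|<1\}}|\tilde w_1|^2\le CN^{-2}E_N(w).$$
Cutting off $\tilde w_1$ across this annulus therefore produces an element of $H_0^1(D)$ with Dirichlet integral at most $CE_N(w)$. The bottom of the spectrum of the hyperbolic plane is $\frac14$. Hence, with respect to hyperbolic area,
$$\int_{D'}|w_1\circ\pi_N|^2\le CE_N(w)\qquad\text{for }N\ge N(D'). \tag{4.5}$$
The constants in (4.4) and (4.5) do not depend on $D'$. Applying these estimates on a larger disc and using (3.2), we obtain
$$\|w\circ\pi_N\|_{*,D'}^2\le CE_N(w)\qquad\text{for large }N. \tag{4.6}$$
In the limit, then, the holes force $w_1$ to vanish on $\partial D$, while $w_0$ extends across $\partial D$ and acquires additional energy outside.

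**Proof of Proposition 2.1.** Closing up $D\times S$ gives the round sphere, by the map $(r,\theta,\xi)\mapsto(e^{i\theta}\tanh r,\ \xi/\cosh r)$. We identify this sphere conformally with $\mathbb R^n\cup\{\infty\}$ so that the added circle is a unit circle $\Gamma$ centred at the origin. The ball $W=\{|x|\ge2\}\cup\{\infty\}$ is a compact subset of $D\times S$, so $\pi_N$ embeds it conformally in $X_N$ for large $N$.

By the disc theorem [20], this embedding extends to a diffeomorphism $\mathbb R^n\cup\{\infty\}\to X_N$. The pulled-back conformal class is represented on $\mathbb R^n$ by a model $b_N$ that equals $\delta$ for $|x|\ge2$. By (4.1),
$$\kappa(b_N)=\kappa(X_N)-\Lambda<0.$$

Put
$$F_N(\phi,v)=\int|\nabla^m\phi|^2+q_{b_N}(\phi+v\cdot x).$$
Fix $v$, and choose $w^v\in C_c^\infty(\mathbb R^n)$ equal to $v\cdot x$ on $B_3$. For $w=\phi+w^v$ we have $q_{b_N}(\phi+v\cdot x)=E_N(w)-E_\delta(w)$. Therefore
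$$F_N(\phi,v)=E_N(w)-2\int_Ww\,(-\Delta)^mw^v\,dx+E_\delta(w^v). \tag{4.7}$$
We claim that for every sequence $\phi_N\in C_c^\infty(\mathbb R^n)$,
$$\liminf_{N\to\infty}F_N(\phi_N,v)\ge0,\quad\text{with strict inequality if $v\cdot x$ is not constant on $\Gamma$.} \tag{4.8}$$

We pass to a subsequence realizing the lower limit, and may assume that $F_N(\phi_N,v)$ is bounded above. Let $w^N=\phi_N+w^v$. Since $(-\Delta)^mw^v$ has integral zero, (4.6) bounds the middle term in (4.7) by $CE_N(w^N)^{1/2}$. Hence $E_N(w^N)$ is bounded.

After subtracting constants and passing to a further subsequence, $w^N\circ\pi_N$ converges weakly in $H^m_{\rm loc}(D\times S)$ to a function $w$. Likewise, $\tilde w_0^N$ converges weakly in $H^1(D_2)$ to a function $h$, and $h=w_0$ on $D$. By (4.4) and (4.5), $w$ satisfies the hypothesis of Lemma 4.1. The middle term of (4.7) thus converges to $-2\int_De(w,w^v)$, and the last term equals $\int_De(w^v)$. Using (4.4) and letting $D'$ exhaust $D$, we get
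$$\liminf F_N(\phi_N,v)\ge\int_De(w-w^v)+c\int_{D_2\setminus D}|\nabla h|^2\ge0 .$$
If this lower bound vanishes, then $h$ is constant on $D_2\setminus D$ and $h-w_0^v$ is constant on $D$. The two traces of $h$ on $\partial D$ agree, and the trace of $w_0^v$ is the restriction of $v\cdot x$ to $\Gamma$. So this restriction is constant. This proves (4.8).

Since $X_N$ is admissible, $F_N(\phi,0)\ge c_N\|\nabla^m\phi\|_{L^2}^2$ for some $c_N>0$. By the Sobolev inequality,
$$F_N(\phi,v)\ge\tfrac12c_N\|\nabla^m\phi\|_{L^2}^2-C_N|v|^2 . \tag{4.9}$$
It follows that $\tau_N(v)=\inf_\phi F_N(\phi,v)$ is a finite quadratic form. Applying (4.8) to the vectors of an orthonormal basis, we see that $\operatorname{tr}\tau_N>0$ for large $N$. Fix such an $N$. A convex combination of the inequality $F_N\ge\tau_N$ with (4.9), giving small weight to the latter, yields (2.9). ∎

## 5. Existence of admissible metrics

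We first localize (2.9). Suppose that $b$ satisfies (2.9), that $\phi\in C^\infty(B_R)$, and that $\sum_{j=1}^m\|\nabla^j\phi\|_{L^{n/j}(B_R)}\le X$. Then, as $R\to\infty$,
$$(1-c_0)\int_{B_R}|\nabla^m\phi|^2+q_b(\phi+v\cdot x)\ge\tau(v)-o(1)X^2 . \tag{5.1}$$
Indeed, $B_R$ contains about $\log R$ dyadic annuli surrounding the support of $b-\delta$. On one of them, all the norms $\|\nabla^j\phi\|_{L^{n/j}}$ are $o(1)X$. Subtract from $\phi$ its mean on that annulus, and cut off there. By the inequalities of Hölder and Poincaré, the annulus contributes $o(1)X^2$ to the integral of the squared $m$-th derivatives. Now apply (2.9).

Next we make $\tau$ positive definite. Choose coordinates in which $\tau$ is diagonal. Place $n$ copies of $b$ far apart, with the coordinates cyclically permuted. The form $q$ of the new model is the sum of those of the copies. Apply (5.1) on large disjoint balls around the copies, with $X=C\|\nabla^m\phi\|_{L^2(\mathbb R^n)}$. This shows that the new model satisfies (2.9) with constant $c_0/2$ and right side $(\operatorname{tr}\tau)|v|^2$. After rescaling and renaming, we may assume that
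$$\operatorname{supp}(b-\delta)\subset B_1,\qquad\kappa(b)<0,\qquad\tau(v)=c_1|v|^2,\quad c_1>0 .$$

**Proof of Theorem 1.1.** Insert $b$ into $g$ as in Section 2. Fix a large number $\mu$, put $\rho^2=\mu r^n$, and let $r\to0$. Then $R\to\infty$, because $n>2$.

By (2.5)–(2.7), the error term in (2.4) and all terms containing $p_a$ add up to $o(1)\|u\|_*^2$. By (5.1),
$$E_{\tilde g}(u)\ge E_g(u)-(1-c_0)\rho^2\sum_a\|\nabla^m\phi_a\|_{L^2(B_R)}^2+c_1\rho^2\sum_a|v_a|^2-o(1)\|u\|_*^2 .$$
Now use (2.3) and (2.6) with $\eta$ much smaller than $c_0$, together with (2.8). We obtain
$$E_{\tilde g}(u)\ge(c-o(1))\|u\|_*^2+(c\mu-C)\|\nabla u\|_{L^2}^2,$$
where $c$ and $C$ do not depend on $\mu$. Hence $\tilde g$ is admissible if $\mu$ is large and $r$ is small.

The metrics $g$ and $\tilde g$ are uniformly equivalent, with a constant depending only on $b$. So the first nonzero eigenvalue of $P_{\tilde g}$ can be made as large as we wish by increasing $\mu$. The modified region has volume $O(r^{-n}\rho^n)\to0$. Finally, each copy of $b$ changes $\kappa$ by $\kappa(b)+O(\rho^2)$, so $\kappa(\tilde g)\to-\infty$. ∎

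**Proof of Corollary 1.2.** Let $g\in\mathcal A^-$. By Brendle's theorem, the flow converges from every metric conformal to $g$. Since $\kappa<0$, a constant multiple of the limit has $Q=-f$. If $e^{2w}g$ and $e^{2w'}g$ both have $Q=-f$, then
$$0\le E_g(w-w')=-\int_Mf\,(e^{nw}-e^{nw'})(w-w')\,dV_g .$$
Hence $w=w'$. ∎

## 6. Perturbations of the Euclidean metric

Let $h$ be a compactly supported field of trace-free symmetric matrices, and let $b_t=e^{th}$. By (2.1), we have an expansion
$$\Theta(t):=\sum_{i=1}^nq_{b_t}(x^i)=t^2\Theta_2(h)+t^3\Theta_3(h)+O(t^4),$$
in which each term contains $n-2$ derivatives.

The form $\Theta_2$ has constant coefficients and is $O(n)$-invariant. At a frequency $\xi\neq0$, the trace-free symmetric matrices split into three inequivalent irreducible representations of the stabilizer of $\xi$. One of them is $\{\hat h:\hat h\xi=0\}$. By Schur's lemma, there is a constant $\beta_n$ such that
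$$\big|\Theta_2(h)-\beta_n\|\nabla^{m-1}h\|_{L^2}^2\big|\le C\|\nabla^{m-2}\operatorname{div}h\|_{L^2}^2 . \tag{6.1}$$

We call $h$ a *TT tensor* if in addition $\operatorname{div}h=0$. Examples are $h_{ij}=\mathcal W_{ikjl}\partial_k\partial_l\Psi$, where $\Psi\in C_c^\infty$ and $\mathcal W$ is a constant algebraic Weyl tensor.

**Proposition 6.1.**

1. *The number $\beta_n$ is a positive multiple of $14-n$.*
2. *If $h$ is TT, then $P_{b_t}x^i=O(t^2)$, and $\kappa(b_t)=-c\,t^2\|\nabla^mh\|_{L^2}^2+O(t^3)$ with $c>0$.*
3. *There is a compactly supported TT tensor with $\Theta_3(h)>0$.*

The second variation of $\kappa$ is known [17], [18]; it falls out of the same calculation.

*Proof.* Let $y^{-2}(dy^2+g_y)$ be the formal Poincaré metric with $g_0=b_t$ [9]. The family $g_y$ is even in $y$. Put $J=\sqrt{\det g_y}$ and $A=g_y^{-1}g_y'$, where a prime denotes $\partial_y$. The Einstein equations give
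$$A'+\frac{1-n}yA-\frac{\operatorname{tr}A}yI+\frac12(\operatorname{tr}A)A-2g_y^{-1}{\rm Ric}(g_y)=O(y^{n-2}), \tag{6.2}$$
$$(\log J)''-\frac1y(\log J)'+\frac14\operatorname{tr}A^2=O(y^n). \tag{6.3}$$
They determine $g_y$ through order $n-2$ and $J$ through order $n$, as local expressions in $g_0$.

Write $[y^j]$ for the coefficient of $y^j$. We use two results of C. R. Graham and M. Zworski [11]. First, $\kappa$ is a positive multiple of $(-1)^m\int[y^n]J\,dx$. Second, each function $u$ has a unique extension $U$, an even polynomial in $y$ of degree at most $n-2$, such that
$$U''+\Big(\frac{1-n}y+\frac{J'}J\Big)U'+\Delta_{g_y}U=\gamma\,y^{n-2}Pu+O(y^n).$$
Here $\gamma$ is a dimensional constant, and the flat case shows that $(-1)^m\gamma>0$. For compactly supported $u$, multiply by $y^{1-n}UJ$, integrate in $x$, and take the coefficient of $y^{-1}$. This gives
$$\gamma E(u)=-\int[y^{n-2}]\Big(\big((U')^2+|dU|_{g_y}^2\big)J\Big)dx . \tag{6.4}$$
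By locality, subtracting the Euclidean version of (6.4) gives a formula for $q_{b_t}(u)$ for every smooth $u$.

Let $h$ be TT, and write $g_y=e^H$ with $H=tH_1+O(t^2)$. Linearizing (6.2) shows that $\hat H_1=\psi(|\xi|y)\hat h$, where $\psi$ is the even polynomial of degree $n-2$ with
$$\psi''+\frac{1-n}y\psi'=\psi+O(y^{n-2}),\qquad\psi(0)=1 .$$
Its coefficients satisfy $j(j-n)\psi_j=\psi_{j-2}$, so $\psi_j$ has the sign $(-1)^{j/2}$.

Since $H_1$ is TT, both $\log J$ and $\partial_j(Jg_y^{ij})$ are $O(t^2)$. The extension of $x^i$ is therefore $x^i+O(t^2)$, and $P_{b_t}x^i=O(t^2)$. After an integration by parts, the correction to $x^i$ contributes $O(t^4)$ to (6.4). Hence
$$\gamma\Theta(t)=-\int[y^{n-2}]\Big((n-2)\log J+\frac12|H|^2-\frac16\operatorname{tr}H^3\Big)dx+O(t^4), \tag{6.5}$$
where we have expanded $J\operatorname{tr}e^{-H}$ and used $\operatorname{tr}H=2\log J$.

Write $\psi^2=\sum a_jy^j$ and $(\psi')^2=\sum\tilde a_jy^j$. Then $a_j$ has the sign $(-1)^{j/2}$. Multiplying the equation for $\psi$ by $\psi$ and by $\psi'$, we obtain, for even $2\le j\le n-2$,
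$$j(j-n)a_j=2(a_{j-2}+\tilde a_{j-2}),\qquad(j-2n+2)\tilde a_j=ja_j .$$
The second relation also holds for $j=0$. In particular,
$$a_{n-2}=-\frac{6\,a_{n-4}}{n^2-4}.$$
By (6.3) and Plancherel's theorem,
$$\int[y^j]\log J\,dx=t^2\,\frac{a_{j-2}}{4j(2n-j)}\,\|\nabla^{j/2}h\|_{L^2}^2+O(t^3) \tag{6.6}$$
for even $4\le j\le n$. This also holds for $j=2$. Indeed, $[y^2]\log J=-{\rm Scal}/(4(n-1))$, and $\int{\rm Scal}\,dx=-\frac14t^2\|\nabla h\|_{L^2}^2+O(t^3)$.

Substituting in (6.5), we find
$$-\gamma\beta_n=\frac{a_{n-4}}{4(n+2)}+\frac{a_{n-2}}2=a_{n-4}\,\frac{n-14}{4(n^2-4)} .$$
Both $\gamma$ and $a_{n-4}$ have the sign $(-1)^m$, so (1) follows. The case $j=n$ of (6.6) completes the proof of (2).

To prove (3), consider first the periodic tensor
$$h=(\cos x^n+\cos2x^n)\,k,\qquad k={\rm diag}(2,-1,-1,0,\dots,0).$$
Let $\Pi$ be the projection onto $e_n^\perp$, and make the ansatz $H=f_1\,e_n\otimes e_n+f_2\Pi+f_3k$, with $f_i=f_i(x^n,y)$. For $i<n$, the $i$-th diagonal entry of $g_y^{-1}{\rm Ric}$ is $-\frac12J^{-1}\partial_n(Je^{-f_1}\partial_nH_{ii})$. The last entry depends on $f_3$ only through $(\partial_nf_3)^2$.

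So (6.2) reduces to three equations, which are invariant under $f_3\mapsto-f_3$. By uniqueness, $f_1,f_2$ are even in $t$ and $f_3$ is odd. Thus $\log J$ and $|H|^2$ are even in $t$. The coefficient of $t^3$ in the parenthesis of (6.5) is then
$$-\tfrac16\operatorname{tr}H_1^3=-\big(\psi(y)\cos x^n+\psi(2y)\cos2x^n\big)^3 .$$
Its mean value is $-\frac34\psi(y)^2\psi(2y)$. The coefficient of $y^{n-2}$ is nonzero, since all contributions to it have the same sign.

The Kulkarni–Nomizu product $\mathcal W$ of $k$ and $e_n\otimes e_n-\frac1{n-3}\Pi$ is a Weyl tensor with $\mathcal W_{injn}=k_{ij}$. Hence $h_{ij}=\mathcal W_{ikjl}\partial_k\partial_l\Psi$ for a periodic function $\Psi(x^n)$. Cutting off $\Psi$ between $B_L$ and $B_{L+1}$ gives compactly supported TT tensors with $\Theta_3=cL^n+O(L^{n-1})$, where $c\ne0$. We take $L$ large and change the sign of $h$ if necessary. ∎

## 7. The case $n\le14$

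By Proposition 6.1, there is a compactly supported TT tensor for which $\Theta(t)$ is asymptotic to a positive multiple of $t^2$ if $n\le12$, and of $t^3$ if $n=14$. Translate it so that its images under the signed permutations of the coordinates have disjoint supports. Add these images, and rescale so that the support lies in $B_1$. For the resulting tensor $h$, symmetry gives
$$q_{b_t}(v\cdot x)=\tfrac1n\Theta(t)|v|^2,$$
and $\Theta$ has the same behaviour as before. In particular, $\Theta(t)\ge ct^3$ for small $t\ge0$.

Since $P_{b_t}x^i=O(t^2)$, we have $|q_{b_t}(v\cdot x,\phi)|\le Ct^2|v|\,\|\phi\|_{*,B_1}$. Also $|q_{b_t}(\phi)|\le Ct\|\phi\|_{*,B_1}^2$. Therefore
$$q_{b_t}(v\cdot x+\phi)\ge\tfrac1{2n}\Theta(t)|v|^2-Ct\|\phi\|_{*,B_1}^2 . \tag{7.1}$$

Let $g$ range over a compact family of metrics. We can use the same points $x_a$ for the whole family, and choose the frames continuously by the Gram–Schmidt process. The estimates of Section 2 are then uniform.

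Fix $\alpha<\alpha'<1$ and a large number $L$. For small $\rho$, put $t_\rho=\rho^{\alpha'}$, and define $r$ by
$$\mu\,\Theta(t_\rho)=L .$$
Then $r^n$ is comparable to $\rho^{2+2\alpha'}$ if $n\le12$, and to $\rho^{2+3\alpha'}$ if $n=14$. So $r\to0$ and $r/\rho\to\infty$ as $\rho\to0$.

For $0\le t\le t_\rho$, let $g_t$ be the metric obtained by inserting $b_t$ into $g$. We apply (7.1) with $\phi=\phi_a+p_a$, and use (2.4)–(2.8). This gives
$$E_{g_t}(u)\ge E_g(u)+c\mu\Theta(t)\|\nabla u\|_{L^2}^2-C\big(t+t\mu\rho^2+Lr^2\big)\|u\|_*^2 . \tag{7.2}$$
The last coefficient tends to zero, because $t\mu\rho^2\le CL\rho^2t_\rho^{-2}$.

Next we estimate $\kappa$. Let $k_a(t)$ be the change in $\kappa$ caused by the $a$-th copy. Proposition 6.1(2) gives $k_a''(t)\le-c$ for small $t$ and $\rho$. The first variation of $\kappa$ at $g$ is the $L^2$ pairing with a smooth tensor, so $k_a'(0)=O(\rho^n)$. Summing over $a$, we get
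$$\kappa(g_t)\le\kappa(g)+Ct-c\,r^{-n}t^2 . \tag{7.3}$$
Here $r^{-n}t_\rho^2\ge cL\rho^{-2}\to\infty$.

Choose $L$ large and then $\rho$ small. By (2.3), (7.2) and (7.3), the metric $g_{t_\rho}$ lies in $\mathcal A^-$ for every $g$ in the family. Moreover, $\|g_{t_\rho}-g\|_{C^{0,\alpha}}\le C\rho^{\alpha'-\alpha}\to0$. This proves the density statement of Theorem 1.3.

Now consider a continuous map from a sphere $S^j$ to $\mathcal A$, or to $\mathcal A^-$. Extend it to a map from the ball to the convex set of all metrics, and apply the deformation above to this family. On the boundary sphere we have $E_g\ge c\|\cdot\|_*^2$ uniformly. By (7.2) and (7.3), the boundary metrics stay in $\mathcal A$, respectively $\mathcal A^-$, for all $0\le t\le t_\rho$, provided that $\rho$ is small. At $t=t_\rho$ the whole ball lies in $\mathcal A^-$. Hence $\mathcal A$ and $\mathcal A^-$ are weakly contractible. As open subsets of a Fréchet space, they are contractible [21].

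Finally, the proof of Corollary 1.2 assigns to each $g\in\mathcal A^-$ a unique solution $w$ of $P_gw+Q_g+e^{nw}=0$. The linearized operator $P_g+ne^{nw}$ is invertible, so $w$ depends continuously on $g$ by the implicit function theorem and elliptic regularity. The map $g\mapsto e^{2w}g$ is a retraction of $\mathcal A^-$ onto $\mathcal T$. Therefore $\mathcal T$ is contractible, and Theorem 1.3 is proved. ∎

## 8. The case $n\ge16$

Here $\beta_n<0$. We show that positivity of $E$ then forces a regularity estimate in a suitable gauge. Put $d=m-1$.

**Lemma 8.1.** *There are constants $\epsilon,C>0$ with the following property. Let $h$ be a smooth trace-free symmetric matrix field on $\overline B_2$ with $|h|\le\epsilon$ and*
$$\partial_j\big((\operatorname{tr}e^{-h})^{m-1}(e^{-h})^{ij}\big)=0 . \tag{8.1}$$
*If $E_{e^h}(u)\ge0$ for all $u\in C_c^\infty(B_2)$, then $\|h\|_{H^d(B_1)}\le C$.*

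*Proof.* Let $X=1+\|\nabla^dh\|_{L^2(B_2)}$. The Gagliardo–Nirenberg inequality gives
$$\|\nabla^jh\|_{L^{2d/j}(B_2)}\le C\epsilon^{1-j/d}X^{j/d},\qquad1\le j\le d . \tag{8.2}$$
Each term in (2.1) has at most $2d$ derivatives on $h$. We integrate by parts until no single factor of $h$ has more than $d$ derivatives. For fixed $u$, it follows from (8.2) that
$$E_{e^h}(u)=\int T^{ij}(\nabla^dh)\,\partial_iu\,\partial_ju\,dx+O_u\big(\epsilon X^2+X^{2-1/d}\big), \tag{8.3}$$
where the $T^{ij}$ are universal quadratic forms with constant coefficients. The same expansion, applied to the functions $x^i$, shows that $\int\operatorname{tr}T(\nabla^dk)\,dx=\Theta_2(k)$ for compactly supported trace-free $k$.

Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. We sum (8.3) over the $2n$ functions $\chi\cos Lx^i$ and $\chi\sin Lx^i$. For these functions,
$$\sum du\otimes du=L^2\chi^2\delta+n\,d\chi\otimes d\chi .$$
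Hence
$$0\le\Theta_2(\chi h)+CL^{-2}X^2+C_L\big(\epsilon X^2+X^{2-1/d}\big). \tag{8.4}$$
Equation (8.1) has the form $\operatorname{div}h=\operatorname{div}G(h)$, where $G$ is smooth and $G(h)=O(|h|^2)$. By (8.2),
$$\|\nabla^{d-1}\operatorname{div}(\chi h)\|_{L^2}\le C\big(\epsilon X+X^{1-1/d}\big).$$
We insert this and (6.1) in (8.4), and use $\beta_n<0$. Given $\eta>0$, we choose $L$ large and then $\epsilon$ small, and obtain
$$\int_{B_1}|\nabla^dh|^2\le\eta\int_{B_2}|\nabla^dh|^2+C_\eta .$$
The hypotheses are scale invariant. So, whenever $B_{2s}(x)\subset B_2$,
$$\int_{B_s(x)}|\nabla^dh|^2\le\eta\int_{B_{2s}(x)}|\nabla^dh|^2+C_\eta s^2 . \tag{8.5}$$

We finish with L. Simon's absorption argument [22]. Let $I<\infty$ be the supremum of the left side of (8.5) over all such balls. Cover $B_s(x)$ by $C(n)$ balls of radius $s/4$ with centres in $B_s(x)$, and apply (8.5) to each of them. This gives $I\le C(n)(\eta I+C_\eta)$. For $\eta=1/(2C(n))$, the lemma follows. ∎

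**Proof of Theorem 1.4.** We obtain the gauge (8.1) from $n$-harmonic maps. This is a variant of the $n$-harmonic coordinates of [14]. For $g$ close to $\delta$ in $C^{0,\alpha}(\overline B_3)$, consider the problem
$$\partial_j\big(\sqrt{\det g}\;|d\Phi|_g^{n-2}g^{jl}\partial_l\Phi\big)=0\ \text{ in }B_3,\qquad\Phi={\rm id}\ \text{ on }\partial B_3 .$$
Its linearization at $(\delta,{\rm id})$ is a multiple of the Lamé operator $\Delta+\frac{n-2}n\nabla\operatorname{div}$. By Schauder theory, this operator is an isomorphism from the $C^{1,\alpha}$ fields vanishing on the boundary onto the divergences of $C^{0,\alpha}$ matrix fields.

The implicit function theorem gives a solution $\Phi$ close to the identity in $C^{1,\alpha}$ and depending continuously on $g$. It is a diffeomorphism of $\overline B_3$, and it is smooth in the interior if $g$ is smooth. Let $e^{h(g)}$ be the metric of determinant one conformal to $\Phi_*g$. The equation for $\Phi$ is conformally invariant, so $h(g)$ satisfies (8.1). Moreover, $h(g)$ is small and depends continuously on $g$ in the uniform norm.

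Choose a chart containing $\overline B_3$ in $M$, and a metric $g_\nu$ on $M$ that is given on $\overline B_3$ by
$$g_\nu=\delta+\nu^{-3/2}\cos(\nu x^n)\,k,$$
with $k$ as in Section 6. As $\nu\to\infty$, we have $g_\nu\to\delta$ in $C^1(\overline B_3)$. The Weyl tensor of $g_\nu$ satisfies
$$W_{injn}=\frac{n-3}{2(n-2)}\,\nu^{1/2}\cos(\nu x^n)\,k_{ij}+o(1).$$
Hence $\int_{B_{1/2}}|W|^d\,dV\to\infty$.

Suppose that $\nu$ is large and that $g_\nu$ is a $C^{0,\alpha}$ limit of admissible metrics. By Lemma 8.1 and weak compactness, $\|h(g_\nu)\|_{H^d(B_1)}\le C$, with $C$ independent of $\nu$. By the Gagliardo–Nirenberg inequality, $\nabla^2h(g_\nu)$ is bounded in $L^d(B_1)$ and $\nabla h(g_\nu)$ is bounded in $L^{2d}(B_1)$. So the Weyl tensor of $e^{h(g_\nu)}$ is bounded in $L^d(B_1)$.

The Weyl tensor is conformally invariant, $\Phi$ is $C^1$-close to the identity, and the conformal factor is close to $1$. Therefore $\int_{B_{1/2}}|W|^d\,dV\le C$ for the metric $g_\nu$. This is impossible for large $\nu$. ∎
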